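\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=2.25cm,right=2.25cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\g{\mathfrak g}
\newcommand\gl{\mathfrak{gl}}
\newcommand\bo{\mathfrak b}
\newcommand\C{\mathfrak C}
\newcommand\B{\mathcal B}
\newcommand\R{\mathcal R}
\newcommand\T{\mathcal T}
\newcommand\K{\mathcal K}
\newcommand\E{\mathcal E}
\newcommand\OO{\mathcal O}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sh{\operatorname{sh}}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{ex}{Example}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
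\newtheorem{lem}{Lemma}

\title{Syzygies, triality and the commuting scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the syzygies of the commuting scheme of any complex reductive Lie algebra form a representation of $GL_3$, although only $GL_2$ acts on the scheme. In particular they satisfy a hard Lefschetz theorem. For $\gl_n$, we prove that the Betti table is bounded by the staircase predicted by Hreinsd\'ottir in 2005. We then consider the factorization of the $K$-polynomial of commuting triples conjectured by Garbali and Zinn-Justin. We prove that it fails for every $n\ge30$, and that it holds for all $n$ once the structure sheaf is replaced with the endomorphisms of a matrix factorization.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{The commuting scheme and its syzygies}
Let $G$ be a connected complex reductive group with nonabelian Lie algebra $\g$, Weyl group $W$ and $N$ positive roots. Fix a nondegenerate invariant form $\langle\ ,\ \rangle$ on $\g$. The {\em commuting scheme}\/ is
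\[
\C=\{(A,B)\in\g^2:\ [A,B]=0\},
\]
and we write $S=\CC[\g^2]$, $R=\CC[\C]$. Both rings carry an action of $GL_2\times G$.

The scheme $\C$ is irreducible of codimension $2N$ \cite{MT,Ri}. Its normalization is Cohen--Macaulay by a theorem of Ginzburg \cite{Gi}. In a recent preprint, Sempliner and Yang \cite[Theorem~1.2]{SY} prove that $\C$ itself is normal and Cohen--Macaulay, which settles the conjecture of Artin and Hochster. Thus $R$ has a minimal free resolution of length $2N$, whose $i^{\rm th}$ term is generated by
\[
\Tor_i:=\Tor_i^S(R,\CC).
\]
We denote by $\Tor_{i,j}$ its part of total degree $j$, by $\Tor_{i,(a,b)}$ its part of degree $a$ in $A$ and $b$ in $B$, and we set $\beta_{i,j}=\dim\Tor_{i,j}$.

The alternating sum of the characters of the $\Tor_i$ is the {\em $K$-polynomial}\/ $K(q_1,q_2)$ of $\C$. Here $q_1,q_2$ record the bidegree, and the variables $x$ of the maximal torus of $G$ are left implicit. For $\g=\gl_n$, Garbali and Zinn-Justin \cite{GZJ} identified it, assuming the Cohen--Macaulay property, with an element of the shuffle algebra and with a partition function of lattice paths. They noticed that it has an unexpected symmetry permuting $q_1$, $q_2$ and $(q_1q_2)^{-1}$. Much less is known about the individual $\Tor_i$; see \cite{Hr} for computations and conjectures.

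\subsection{Triality}\label{sec:intro-triality}
For an $S$-module $M$, $\Tor^S(M,\CC)$ is the homology of the Koszul complex $M\otimes\Lambda(dA,dB)$, whose differential $\partial$ is contraction with the Euler vector field. The $2$-forms
\begin{equation}\label{eq:xi}
\xi_1=\tfrac13\langle d[A,B],dA\rangle,\qquad \xi_2=\tfrac13\langle d[A,B],dB\rangle
\end{equation}
satisfy $\partial\xi_1=\langle[A,B],dA\rangle$ and $\partial\xi_2=\langle[A,B],dB\rangle$. They therefore define classes in $\Tor_{2,3}$, which correspond to the two linear syzygies $\langle A,[A,B]\rangle=\langle B,[A,B]\rangle=0$. These classes act by multiplication on $\Tor^S(M,\CC)$ for every $R$-module $M$.

Introduce a third variable $C\in\g$. Let $U=\CC^3$, and let $GL_3=GL(U)$ act on
\[
P=\CC[\g^3]=\Sym(U\otimes\g^*)
\]
by linear substitutions of $A,B,C$. The weights of $U$ are $q_1,q_2,q_3$, and $\kappa=q_1q_2q_3$ stands for the determinant. The stabilizer of $S\subset P$ is a parabolic subgroup $\Pi\subset GL_3$. It is generated by $GL_2\times GL_1$ and the substitutions $C\mapsto C+t_1A+t_2B$.

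Given a finitely generated $GL_2\times G$-equivariant $R$-module $M$, define
\begin{equation}\label{eq:Theta}
\Theta^\epsilon(M)=\bigoplus_{k\ge0}\Tor^S_{2k+\epsilon}(M,\CC)\otimes q_3^N\kappa^{-k},\qquad \epsilon=0,1.
\end{equation}
This is a representation of $\Pi\times G$: the group $GL_1$ acts only through the indicated characters, and $C\mapsto C+t_1A+t_2B$ acts by $\exp(t_1\xi_1+t_2\xi_2)$.

Our main result is the following.
\begin{thm}\label{thm:triality}
The action of $\Pi\times G$ on $\Theta^0(R)$ and on $\Theta^1(R)$ extends uniquely to an action of $GL_3\times G$. The same is true if $R$ is replaced with the coordinate ring $\R$ of the normalized isospectral commuting variety, or with any $W$-isotypic component of $\R$.
\end{thm}

The new operators change the homological degree, and do not come from automorphisms of $\C$. In terms of Betti numbers, the theorem has the following consequences.
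\begin{cor}\label{cor:betti}
\begin{enumerate}
\item[(a)] (Hard Lefschetz.) For all $i,b$ and all $k\ge0$, multiplication by $\xi_1^k$ is an isomorphism of $G$-modules
\[
\Tor_{i,(N-k,\,b)}\ \xrightarrow{\ \sim\ }\ \Tor_{i+2k,(N+k,\,b+k)}.
\]
\item[(b)] Each diagonal $\bigoplus_{2j-3i=e}\Tor_{i,j}$ of the Betti table is a representation of $SL_3$, and
\begin{equation}\label{eq:balance}
\sum_{2j-3i=e}(j-2N)\,\beta_{i,j}=0.
\end{equation}
\item[(c)] At $q_1q_2q_3=1$, $q_3^NK(q_1,q_2)$ is a virtual character of $SL_3\times G$.
\end{enumerate}
\end{cor}
Part (c) accounts for the symmetry found in \cite{GZJ}, and extends it to all types.

\begin{ex}\label{ex:3}
For $\gl_3$, the nonzero Betti numbers \cite{Hr}, listed along diagonals, are
\[
\begin{array}{c|l|l|l}
e&j&\beta_{i,j}&SL_3\text{-module}\\\hline
0&0,3,6,9&1,2,3,4&\Sym^3U\\
1&2,5,8&8,32,32&8\,\Sym^2U\oplus8\,U^*\\
2&4,7,10&31,58,1&28\,U\oplus\Sym^2U^*\\
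3&6&28&28\,\CC
\end{array}
\]
\end{ex}

\begin{ex}
The conjectural Betti table for $\gl_4$ in \cite[\S4]{Hr} has two undetermined entries, $c=\beta_{8,13}$ and $d=\beta_{7,13}$. They lie on the diagonals
\[
e=2:\quad 108,\ 466,\ 844,\ c,\ 908,\ 4\qquad\qquad e=5:\quad 1922,\ d,\ 90
\]
which start at $j=4$ and $j=10$ respectively. Granting the other entries, \eqref{eq:balance} forces $c=1222$ and $d=3484$. This agrees with the relation $c-d=-2262$ obtained there from the Hilbert series. The four remaining diagonals of that table satisfy \eqref{eq:balance} as they stand.
\end{ex}

\subsection{The staircase}
Now let $\g=\gl_n$, $n\ge2$, so that $N=\binom n2$. Hreinsd\'ottir \cite[\S5]{Hr} conjectured that the Betti table is bounded by a staircase of slope $1/2$, made of products of the equations and the two linear syzygies. We prove:
\begin{thm}\label{thm:staircase}
For $\g=\gl_n$ one has $\beta_{i,j}=0$ whenever $2j<3i$, and
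\[
\bigoplus_{k\ge0}\Tor_{2k,3k}=\CC[\xi_1,\xi_2]/(\xi_1,\xi_2)^{N+1}.
\]
In particular $\beta_{2k,3k}=k+1$ for $0\le k\le N$. Furthermore $\Tor_{2k+1,3k+2}$ contains $\mathfrak{sl}_n\otimes\Sym^k\CC^2$ for $0\le k<N$.
\end{thm}
The conjecture also predicts that the last inclusion is an equality. This is false for $n=3$ by Example~\ref{ex:3}, and we do not prove it for larger $n$.

\subsection{The triple commuting scheme}
Let $\hat\C_n\subset\gl_n^3$ be the scheme $[A,B]=[B,C]=[C,A]=0$. We write $K_n$, $\hat K_n$ for the $K$-polynomials of the schemes of commuting pairs and triples. We write $D_n$, $\hat D_n$ for their multidegrees, i.e., the terms of lowest degree after the substitution $q_a\mapsto1-q_a$, $x_i\mapsto1-x_i$. To explain the symmetry of $K_n$, Garbali and Zinn-Justin proposed:
\begin{conj}[{\cite[\S5.3]{GZJ}}]\label{conj}
At $q_1q_2q_3=1$, one has $\hat K_n(q_1,q_2,q_3)=K_n(q_1,q_2)\,K_n(q_1^{-1},q_2^{-1})$.
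\end{conj}

\begin{thm}\label{thm:false}
For every $n$, $\hat D_n$ is not divisible by $q_1+q_2+q_3$. Hence the restriction of $\hat K_n$ to $q_1q_2q_3=1$ vanishes at the identity of the torus to order exactly $3n^2-\dim\hat\C_n$. Conjecture~\ref{conj} is false for all $n\ge30$.
\end{thm}

The right hand side of the conjecture is nevertheless the class of a natural sheaf on $\hat\C_n$:
\begin{thm}\label{thm:true}
For every $n$ there is a torus-equivariant, $\ZZ/2$-graded coherent sheaf of algebras $\mathcal H=\mathcal H^0\oplus\mathcal H^1$ on $\hat\C_n$ with the following properties.
\begin{enumerate}
\item[(a)] The unit $\OO_{\hat\C_n}\to\mathcal H$ is an isomorphism wherever $A$ has distinct eigenvalues.
\item[(b)] At $q_1q_2q_3=1$, the $K$-polynomials satisfy $K(\mathcal H^0)-K(\mathcal H^1)=K_n(q_1,q_2)\,K_n(q_1^{-1},q_2^{-1})$.
\end{enumerate}
Consequently, if $\hat\C_n$ is irreducible, then $\hat D_n=D_n^2$ at $q_1+q_2+q_3=0$.
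\end{thm}
Irreducibility is known for $n\le10$ \cite{Si}. The leading term of Conjecture~\ref{conj} is therefore correct for $n\le 10$ and incorrect for $n\ge30$.

The result of \cite{SY} is used only to identify $R$ with its normalization in Theorems~\ref{thm:triality} and \ref{thm:staircase}. Theorems~\ref{thm:false} and \ref{thm:true} do not depend on it.

\subsection{Plan of the paper}
In \S\ref{sec:triality} we reinterpret the syzygies of $R$ over a $GL_3$-invariant cubic hypersurface, and prove Theorem~\ref{thm:triality}. In \S\ref{sec:staircase} we establish a vanishing theorem on the flag variety and deduce Theorem~\ref{thm:staircase}. In \S\ref{sec:triples} we prove Theorem~\ref{thm:false} by localization on a Quot scheme, then Theorem~\ref{thm:true}, and we conclude with a few remarks.

\section{Syzygies over a cubic hypersurface}\label{sec:triality}
Define
\[
w=\langle[A,B],C\rangle\in P,\qquad \bar P=P/(w).
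\]
The cubic $w$ is alternating in $A,B,C$, so it has weight $\kappa$ under $GL_3$, and $GL_3\times G$ acts on $\bar P$. Trading the equations $[A,B]=0$ for the function $w$ is an instance of the Koszul equivalence of \cite{Is}. It is used for this potential by P\u adurariu and Toda \cite{PT}, and the complex $\mathcal N$ below is, for $\gl_n$, a Hall product in their sense. We give direct arguments, because we need to follow the action of $\Pi$.

\subsection{Ginzburg's resolution}\label{sec:ginzburg}
Let $\B$ be the variety of Borel subalgebras $\bo\subset\g$. Its tangent and cotangent bundles $\T$ and $\Omega$ have rank $N$, and fibers $\g/\bo$ and $[\bo,\bo]$. On the vector bundle
\[
Y_2=\{(\bo,A,B):\ A,B\in\bo\}\subset\B\times\g^2
\]
the commutator $[A,B]$ is a section of $\Omega$. Let $\iota$ be the contraction of $\Lambda^\bullet\T$ with this section. We use the following results of \cite{Gi}: the DG resolution described in \S1.4 there, and Corollary~1.5.1.
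\begin{prop}[Ginzburg]\label{prop:ginzburg}
The hypercohomology of the Koszul complex $(\Lambda^\bullet\T\otimes\OO_{Y_2},\iota)$ is concentrated in degree $0$. It is equal there to the coordinate ring $\R$ of the normalized isospectral commuting variety. The group $W$ acts on $\R$, and $\R^W$ is the coordinate ring of the normalization of $\C$.
\end{prop}
The isospectral variety lies in $\g^2\times\mathfrak t^2$, where $\mathfrak t$ is a Cartan subalgebra, and is stable under $GL_2$. An action lifts uniquely to the normalization. So the identification above is $GL_2\times G$-equivariant, and $W$ commutes with $GL_2\times G$. By \cite{SY}, $\R^W=R$.

\subsection{The action of the parabolic subgroup}
Let $M$ be as in \S\ref{sec:intro-triality}. Then $M[C]=M\otimes_SP$ is a $\Pi\times G$-equivariant $P$-module, and it is annihilated by $w$.

\begin{lem}\label{lem:tate}
For $k\gg0$ and $\epsilon=0,1$, there is an isomorphism of representations of $\Pi\times G$, natural in $M$,
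\[
\Tor^{\bar P}_{2k+\epsilon}(M[C],\CC)\otimes q_3^N\kappa^{-k}\cong\Theta^\epsilon(M).
\]
\end{lem}
\begin{proof}
Tate's resolution \cite{Ta} of $\CC$ over $\bar P$ is the differential graded algebra
\[
\bar P\otimes\Lambda(dA,dB,dC)\otimes\CC[\theta_0],\qquad \deg\theta_0=2,\qquad \partial\theta_0=\tfrac13dw,
\]
where $\partial$ acts on forms by contraction with the Euler vector field. It is $GL_3\times G$-equivariant if $\theta_0$ is given weight $\kappa$. Replace the generator $\theta_0$ with
\[
\theta=\theta_0+\tfrac13\langle d[A,B],dC\rangle.
\]
We have $dw=\langle d[A,B],C\rangle+\langle[A,B],dC\rangle$ and
\[
\partial\langle d[A,B],dC\rangle=2\langle[A,B],dC\rangle-\langle d[A,B],C\rangle.
\]
Therefore $\partial\theta=\langle[A,B],dC\rangle$, which becomes zero after tensoring with $M[C]$.

The element $\theta$ has weight $\kappa$ under $GL_2\times GL_1$. By \eqref{eq:xi}, the substitution $C\mapsto C+t_1A+t_2B$ sends it to $\theta+t_1\xi_1+t_2\xi_2$. It follows that $M\otimes\Lambda(dA,dB)[\theta]$ is a $\Pi$-stable subcomplex of the complex computing $\Tor^{\bar P}(M[C],\CC)$. Its inclusion is a quasi-isomorphism, since $\CC[C]\otimes\Lambda(dC)$ resolves $\CC$. Hence, writing $\theta^{(l)}=\theta^l/l!$,
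\[
\Tor_m^{\bar P}(M[C],\CC)=\bigoplus_{l\ge0}\Tor^S_{m-2l}(M,\CC)\,\theta^{(l)}.
\]
The substitution sends $y\,\theta^{(l)}$ to $\sum_r\frac1{r!}(t_1\xi_1+t_2\xi_2)^r\,y\,\theta^{(l-r)}$. Once $m$ exceeds the projective dimension of $M$, every $\Tor_i^S(M,\CC)$ with $i\equiv m\pmod2$ occurs in the sum. Erasing the factors $\theta^{(l)}$ then gives \eqref{eq:Theta}.
\end{proof}

\subsection{Two Koszul complexes}
Set $Y=Y_2\times\g$, the last coordinate being $C$, and let $Y_0\subset Y$ be the hypersurface $w=0$. The next lemma is a case of Shamash's construction \cite{Sh}.

\begin{lem}\label{lem:shamash}
Let $(\K,\delta)$ be a bounded complex of vector bundles on $Y$. Let $h$ be an operator of homological degree $1$ with $h^2=0$ and $\delta h+h\delta=w$. Then
\[
L=\K[\theta]/w\K[\theta],\qquad\deg\theta=2,\qquad D=\delta+h\,\partial_\theta
\]
is a complex of vector bundles on $Y_0$, and the natural map $\K\to L$ is a quasi-isomorphism.
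\end{lem}
\begin{proof}
On $\K[\theta]$ we have $D^2=w\partial_\theta$. The operator $\partial_\theta$ is surjective with kernel $\K$, and $w$ is a nonzerodivisor. We argue with local sections.

A cycle of $L$ is represented by some $y$ with $Dy=w\partial_\theta z$ for some $z$. Then $D(y-Dz)=0$. Applying $D$ again gives $\partial_\theta(y-Dz)=0$, so $y-Dz$ is a cycle of $\K$ with the same class in $L$.

Conversely, suppose that a cycle $y$ of $\K$ is a boundary in $L$, say $y=Dy'+w\partial_\theta z=D(y'+Dz)$. Then $Dy=0$ gives $\partial_\theta(y'+Dz)=0$, so $y$ is a boundary in $\K$.
\end{proof}

The image of $C$ in $\g/\bo$ is a section of $\T$ on $Y$. It is unchanged by $C\mapsto C+t_1A+t_2B$, and its zero scheme is
\[
Y'=\{(\bo,A,B,C):\ A,B,C\in\bo\}\subset Y_0.
\]
The key point is that $Y'$ is stable under the whole of $GL_3$. Thus
\[
\mathcal N=R\Gamma(Y',\det\T)
\]
is a $GL_3\times G$-equivariant complex of $\bar P$-modules, with bounded and finitely generated cohomology.

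\begin{prop}\label{prop:compare}
For $m\gg0$ there is an isomorphism of representations of $\Pi\times G$
\[
\Tor^{\bar P}_m(\R[C],\CC)\otimes q_3^N\cong\Tor^{\bar P}_{m+N}(\mathcal N,\CC).
\]
\end{prop}
\begin{proof}
Let $\varepsilon$ be exterior multiplication by the image of $C$ on $\Lambda^\bullet\T\otimes\OO_Y$. Then $\iota^2=\varepsilon^2=0$ and $\iota\varepsilon+\varepsilon\iota=w$. We apply Lemma~\ref{lem:shamash} in two ways, each time giving $\theta$ weight $\kappa$.
\begin{itemize}
\item Place $\Lambda^c\T\otimes(q_1q_2)^c$ in degree $c$, and take $(\delta,h)=(\iota,\varepsilon)$. Call the result $L$. By Proposition~\ref{prop:ginzburg}, $R\Gamma(Y_0,L)$ has cohomology only in degree $0$, equal to $\R[C]$.
\item Place $\Lambda^c\T\otimes q_3^{N-c}$ in degree $N-c$, and take $(\delta,h)=(\varepsilon,\iota)$. Call the result $L'$. This time $\K$ is the Koszul resolution of $\OO_{Y'}\otimes\det\T$, so $R\Gamma(Y_0,L')=\mathcal N$.
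\end{itemize}
Both complexes are $\Pi\times G$-equivariant. For $y\in\Lambda^c\T$, consider the assignment
\[
y\,\theta^{(l)}\longmapsto y\,\theta^{(l+c)}.
\]
It maps $L_m\otimes q_3^N$ to $L'_{m+N}$, and preserves weights because $q_3^N(q_1q_2)^c\kappa^l=q_3^{N-c}\kappa^{l+c}$. It is bijective for $m\ge N$. For $m>N$ we have $l\ge1$, and then it carries $\iota+\varepsilon\partial_\theta$ to $\varepsilon+\iota\partial_\theta$. So the quotient complexes $L_{\ge N}\otimes q_3^N$ and $L'_{\ge2N}$ are isomorphic up to a shift by $N$.

The discarded subcomplexes $L_{<N}$ and $L'_{<2N}$ are bounded, and their terms are restrictions of vector bundles $\mathcal F$ on $Y$. For such a bundle,
\[
R\Gamma(Y_0,\mathcal F|_{Y_0})=R\Gamma(Y,\mathcal F)\otimes^L_P\bar P.
\]
This is a perfect complex over $\bar P$, since $Y\to\g^3$ is proper and $P$ is regular. The discarded subcomplexes therefore do not contribute to $\Tor^{\bar P}_m(-,\CC)$ for $m\gg0$.
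\end{proof}

\subsection{Proof of Theorem~\ref{thm:triality}}
By Lemma~\ref{lem:tate} and Proposition~\ref{prop:compare}, $\Theta^\epsilon(\R)$ is the restriction to $\Pi\times G$ of a finite-dimensional representation of $GL_3\times G$.

Any $\Pi$-equivariant linear map $\varphi$ between finite-dimensional representations of $GL_3$ is $GL_3$-equivariant. Indeed, $g\mapsto g\varphi g^{-1}$ is a morphism from the connected projective variety $GL_3/\Pi$ to a vector space, hence is constant. This gives uniqueness. It also shows that $W$, which commutes with $\Pi$ on $\Theta^\epsilon(\R)$, commutes with $GL_3$. Every $W$-isotypic component is therefore $GL_3$-stable, and in particular so is $\Theta^\epsilon(\R)^W=\Theta^\epsilon(R)$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
With $i=2k+\epsilon$, the space $\Tor_{i,(a,b)}$ has $GL_3$-weight $(a-k,\,b-k,\,N-k)$.

The operator $\xi_1$ is the raising operator of an $\mathfrak{sl}_2$-triple whose semisimple element $\mathrm{diag}(1,0,-1)$ acts by $a-N$. This gives (a).

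The center of $GL_3$ acts on $\Tor_{i,j}$ with exponent $N+\frac12(2j-3i+3\epsilon)$, so each diagonal is a subrepresentation. The element $\mathrm{diag}(1,1,-2)\in\mathfrak{sl}_3$ acts by $j-2N$ and has trace zero, which gives (b).

Finally, the expression in (c) is the character of $\Theta^0(R)-\Theta^1(R)$.
\end{proof}

\section{The staircase}\label{sec:staircase}
In this section $G=GL_n$. We write $\B_n$ for its flag variety, and
\[
\E^k=\Lambda^k(U\otimes\Omega)\otimes\det\T.
\]

\subsection{A vanishing theorem}
\begin{prop}\label{prop:vanishing}
One has $H^p(\B_n,\E^k)=0$ for $k>N+2p$. Furthermore $H^0(\B_n,\E^N)=\Sym^NU$, with trivial action of $GL_n$.
\end{prop}
\begin{proof}
We label line bundles so that $\T$ has the positive roots as its weights. Suppose that the irreducible representation of highest weight $\lambda$ occurs in $H^p(\B_n,\E^k)$.

We first bound $\lambda$. The bundle $\E^k$ is filtered by line bundles of weights $\chi=2\rho-\sum_{\alpha>0}m_\alpha\alpha$ with $0\le m_\alpha\le3$, so that
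\[
\chi+\rho=\sum_{\alpha>0}(\tfrac32-m_\alpha)\alpha.
\]
Any $r$ coordinates of this vector add up to at most $\frac32r(n-r)$. By Bott's theorem \cite{Bo}, $\lambda+\rho$ is a permutation of some $\chi+\rho$. Hence $\lambda_1+\dots+\lambda_r\le r(n-r)$, which is the degree bound of the shuffle algebra in \cite{GZJ}. Since $\lambda$ is weakly decreasing with sum zero,
\begin{equation}\label{eq:window}
\lambda_{r+1}\ge-r,\qquad 0\le r<n.
\end{equation}

We now use induction on $n$, the case $n=1$ being trivial. Consider the fibration $\B_n\to\PP=\PP^{n-1}$ with fiber $\B_{n-1}$, and let $N'=N-(n-1)$. The bundle $\E^k$ has a filtration with quotients
\[
\E^{k'}_{\rm rel}\otimes\Lambda^{k''}(U\otimes\Omega_\PP)\otimes\det\T_\PP,\qquad k'+k''=k,
\]
where $\E^{k'}_{\rm rel}$ is formed with the relative cotangent bundle. By the Leray spectral sequence, $\lambda$ occurs in $H^{p''}(\PP,\mathcal F)$, where $\mathcal F$ is an irreducible homogeneous constituent of
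\[
H^{p'}(\B_{n-1},\E^{k'})\otimes\Lambda^{k''}(U\otimes\Omega_\PP)\otimes\det\T_\PP,\qquad p'+p''=p.
\]
By induction, $k'\le N'+2p'$. The highest weight of $\mathcal F$ has first coordinate $n-1-k''$, so Bott's theorem on $\PP$ gives
\begin{equation}\label{eq:bott}
\lambda_{p''+1}=n-1-k''+p''.
\end{equation}
With \eqref{eq:window}, this yields $k''\le n-1+2p''$. Adding the two inequalities proves $k\le N+2p$.

If $p=0$ and $k=N$, both inequalities are equalities. Then \eqref{eq:bott} gives $\lambda_1=0$, so $\lambda=0$. Thus $H^0(\B_n,\E^N)$ is the space of invariants of the upper triangular group in
\[
\Lambda^N(U\otimes\mathfrak n)\otimes(\det\mathfrak n)^{-1},\qquad\mathfrak n=\bigoplus_{i<j}\CC E_{ij}.
\]
It contains $\Sym^NU\otimes\Lambda^N\mathfrak n\otimes(\det\mathfrak n)^{-1}$, and we show by induction that there is nothing else.

Write $\mathfrak n=\mathfrak u\oplus\mathfrak n'$, where $\mathfrak u$ is the first row. Invariance under the first diagonal entry forces an invariant $y$ to have exactly $n-1$ factors from $U\otimes\mathfrak u$. Invariance under the Borel subgroup of $GL_{n-1}$ and Frobenius reciprocity then place $y$ in
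\[
\Big(\Lambda^{n-1}(U\otimes\mathfrak u)\otimes(\det\mathfrak u)^{-1}\otimes H^0(\B_{n-1},\E^{N'})\Big)^{GL_{n-1}}=\Sym^{n-1}U\otimes\Sym^{N'}U.
\]
In other words, $y$ involves each $E_{ij}$ exactly once. As a tensor in $U^{\otimes N}$, it is symmetric in the positions of the first row, and symmetric in the remaining positions. This finishes the proof for $n=2$. For $n\ge3$, the same argument applied to the last column shows that $y$ is symmetric in the positions $(1,n)$ and $(2,n)$. So $y$ is completely symmetric.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:staircase}}
The Koszul resolution of $Y_2$ in $\B_n\times\g^2$ shows that $\Tor^S_s(\OO_{Y_2},\CC)$ is the bundle $\Lambda^s(\Omega\oplus\Omega)$, in total degree $s$. Combine this with Proposition~\ref{prop:ginzburg}, in which $\Lambda^c\T$ has total degree $2c$. The hypercohomology spectral sequences bound the dimension of $\Tor^S_i(\R,\CC)$ in degree $j$ by that of
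\[
\bigoplus H^p\big(\B_n,\Lambda^s(\Omega\oplus\Omega)\otimes\Lambda^c\T\big),
\]
the sum being over all $p,s,c$ with $i=s+c-p$ and $j=s+2c$.

Since $\Lambda^c\T=\Lambda^{N-c}\Omega\otimes\det\T$, the bundles with a given value of $k=s+N-c$ add up to $\E^k$. For a nonzero term, Proposition~\ref{prop:vanishing} gives
\[
2j-3i=N-k+3p\ge p\ge0.
\]
As $R$ is a direct summand of $\R$, we conclude that $\beta_{i,j}=0$ for $2j<3i$. Equality $2j=3i$ requires $p=0$ and $k=N$, so
\begin{equation}\label{eq:upper}
\sum_{2j=3i}\beta_{i,j}\le\dim\Sym^NU.
\end{equation}

The lower bounds come from Theorem~\ref{thm:triality}. The class $1\in\Tor_0$ has weight $(0,0,N)$ and is $SL_2$-invariant. The root vectors that raise the exponent of $q_3$ lower the homological degree by $2$, so they annihilate it. It therefore generates a copy of $\Sym^NU$, with basis $\xi_1^a\xi_2^b$, $a+b\le N$. By \eqref{eq:upper}, this exhausts the diagonal $2j=3i$.

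Likewise, $\Tor_1$ is a copy of $\mathfrak{sl}_n$ of weight $(1,1,N)$, annihilated by the same root vectors. It generates $\mathfrak{sl}_n\otimes\det U\otimes\Sym^{N-1}U$, whose part of homological degree $2k+1$ is $\mathfrak{sl}_n\otimes\Sym^k\CC^2$.\qed

\section{Application to the triple commuting scheme}\label{sec:triples}
\subsection{Proof of Theorem~\ref{thm:false}}
Let $Z=\sum_\nu m_\nu Z_\nu$ be the sum of the irreducible components of $\hat\C_n$ of maximal dimension, with their multiplicities $m_\nu>0$. Its multidegree is $\hat D_n$ \cite[Ch.~8]{MS}. In this subsection $q_1,q_2,q_3$ are additive variables, and $\hbar=q_1+q_2+q_3$.

Effectivity of $Z$ does not suffice to prove that $\hbar\nmid\hat D_n$: cutting any invariant variety with the hypersurface $\tr(ABC)=0$ multiplies its multidegree by $\hbar$. We shall instead extract a nonzero intersection number from $Z$, and show that it would vanish if $\hbar$ divided $\hat D_n$. The second step is a pole-by-pole argument in the spirit of those used for shuffle algebras in \cite{Ne}.

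\subsubsection{Localization on the Quot scheme}
Let $Q$ be the Quot scheme of length $n$ quotients of $\OO_{\CC^3}^{\oplus n}$. It is the quotient by $GL_n$ of the space of $(A,B,C,v_1,\dots,v_n)$, where $(A,B,C)\in\hat\C_n$ and the vectors $v_j$ generate $\CC^n$ under $A,B,C$. Requiring $(A,B,C)\in Z_\nu$ defines an irreducible component $Q_\nu$. We put $Z_Q=\sum m_\nu Q_\nu$.

The torus $(\CC^\times)^3\times(\CC^\times)^n$ acts on $Q$, with equivariant parameters $q_a$ and $u_j$. Its fixed points are the $n$-tuples $\vec\pi=(\pi_1,\dots,\pi_n)$ of plane partitions of total size $n$. The weights of the tautological bundle $\mathcal V$ at $\vec\pi$ form the multiset
\[
x_{\vec\pi}=\{u_j+s_1q_1+s_2q_2+s_3q_3:\ 1\le j\le n,\ s\in\pi_j\}.
\]
Let $e_{\vec\pi}\in\QQ(q,u)$ be the equivariant multiplicity of $Z_Q$ at $\vec\pi$ \cite[\S4]{Br}. For a symmetric polynomial $f$ in $n$ variables, the equivariant integral of $f(\mathcal V)$ over $Z_Q$ is
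\[
I(f)=\sum_{\vec\pi}e_{\vec\pi}\,f(x_{\vec\pi}).
\]

\begin{lem}\label{lem:quot}
\begin{enumerate}
\item[(a)] Each $e_{\vec\pi}$ has a well-defined restriction $\bar e_{\vec\pi}$ to $\hbar=0$.
\item[(b)] If $\hbar$ divides $\hat D_n$, then $\bar e_{\vec\pi}=0$ when every $\pi_j$ is a single box.
\item[(c)] If $\pi_l=\emptyset$, then $e_{\vec\pi}\prod_{x\in x_{\vec\pi}}(x-u_l)$ does not depend on $u_l$.
\item[(d)] For every $f$, $I(f)\in\QQ[q_1^{\pm1},q_2^{\pm1},q_3^{\pm1},u_1,\dots,u_n]$.
\item[(e)] For some $f$, the restriction of $I(f)$ to $\hbar=0$ is nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The denominator of $e_{\vec\pi}$ divides the product of the weights of the Zariski tangent space $\bigoplus_{j,l}\Hom(I_j,\OO/I_l)$, where $I_j$ is the monomial ideal of $\pi_j$. The weights with $j\ne l$ involve $u_l-u_j$. Those with $j=l$ are not multiples of $\hbar$, by \cite[Lemma~4.1]{BF}.

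(b) The open subset where the $v_j$ form a basis is isomorphic to $\hat\C_n$, and this fixed point is its origin. Up to sign, its multiplicity is $\hat D_n(q,\pm u)/\prod_{a,i,j}(q_a+u_i-u_j)$.

(c) Near $\vec\pi$, the vectors other than $v_l$ already generate $\CC^n$. There $Z_Q$ is the total space of $\mathcal V$, twisted by $-u_l$, over the analogous cycle without $v_l$.

(d) The Quot-to-Chow morphism $\gamma:Q\to\Sym^n\CC^3$ is projective. Composing it with the power sums of degrees $1,\dots,n$ in each of the three coordinates gives a proper map to $\CC^{3n}$. The weights of the target are nonzero multiples of the $q_a$. Pushing forward to it proves (d).

(e) A general point of $Z_\nu$ lies on no other component. Suppose that it has $r_\nu$ distinct joint eigenvalues, with multiplicities $\mu_1,\dots,\mu_{r_\nu}$. We can add scalars to $A,B,C$ independently on each generalized eigenspace without leaving $Z_\nu$. Hence $\Sigma_\nu=\gamma(Q_\nu)$ is the image of the finite map $(\CC^3)^{r_\nu}\to\Sym^n\CC^3$, $(p_i)\mapsto\sum\mu_ip_i$.

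Let $r=\max r_\nu$ and $k=\dim Z_Q-3r$. The class $\gamma_*(c_1(\mathcal V)^k\cap[Q_\nu])$ lies in the equivariant Chow group of $\Sigma_\nu$ in dimension $3r$. It vanishes if $r_\nu<r$. If $r_\nu=r$, it is a positive multiple of $[\Sigma_\nu]$, because $\det\mathcal V$ is $\gamma$-ample. In that case $\int_{\Sigma_\nu}1$ is a positive rational multiple of $\int_{(\CC^3)^r}1=\pm(q_1q_2q_3)^{-r}$. So $I((x_1+\dots+x_n)^k)$ is a nonzero rational multiple of $(q_1q_2q_3)^{-r}$.
\end{proof}

\subsubsection{Shadows of plane partitions}
At $\hbar=0$, the weight of a box only depends on its image in the triangular lattice $\ZZ^3/\ZZ(1,1,1)$. We identify this lattice with the $\ZZ$-span of $q_1,q_2,q_3$ modulo $\hbar$. The multiset of images of the boxes of $\pi$ will be called its {\em shadow} $\sh(\pi)$. The boxes of $\pi$ on a ray of direction $(1,1,1)$ in $\ZZ_{\ge0}^3$ form an initial segment, so $\sh(\pi)$ determines $\pi$.

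\begin{lem}\label{lem:shadow}
If $\pi$ has at least two boxes, there is a $\sigma\in\sh(\pi)$ such that the translate $\sh(\pi)-\sigma$ is not the shadow of a plane partition.
\end{lem}
\begin{proof}
After permuting the axes, we may assume that $\pi$ contains $(1,0,0)$. Choose a real linear form $\ell$ on the lattice with $\ell(q_1),\ell(q_2)>0$, and let $\sigma$ maximize $\ell$ on $\sh(\pi)$.

Suppose that $\sh(\pi')=\sh(\pi)-\sigma$. Then $\ell\le0$ on $\sh(\pi')$, so $\pi'$ contains neither $(1,0,0)$ nor $(0,1,0)$. It is therefore a column along the third axis, and $\sh(\pi)$ lies on a line parallel to $q_3$. This is impossible, since $\sh(\pi)$ contains $0$ and $q_1$.
\end{proof}

\subsubsection{Nondivisibility}
Suppose that $\hbar$ divides $\hat D_n$, and set $\hbar=0$ from now on. By Lemma~\ref{lem:quot}(a) and (e), the set $\mathcal P$ of fixed points with $\bar e_{\vec\pi}\ne0$ is nonempty. Choose $\vec\pi\in\mathcal P$ with as many nonempty parts as possible. By Lemma~\ref{lem:quot}(b), there are indices $j,l$ with $|\pi_j|\ge2$ and $\pi_l=\emptyset$. Let $\sigma$ be given by Lemma~\ref{lem:shadow} for $\pi_j$.

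We regard all quantities as functions of $u_l$ over the field $\mathbb F=\QQ(q_1,q_2,(u_i)_{i\ne l})$. Write $x^0_{\vec\pi'}$ for the value of the multiset $x_{\vec\pi'}$ at $u_l=u_j+\sigma$.

We claim that $\vec\pi'\in\mathcal P$ and $x^0_{\vec\pi'}=x^0_{\vec\pi}$ imply $\vec\pi'=\vec\pi$. Sorting the weights according to the variable $u_i$ that they contain, we find $\pi'_i=\pi_i$ for $i\ne j,l$, and
\[
\sh(\pi'_j)\sqcup\big(\sigma+\sh(\pi'_l)\big)=\sh(\pi_j).
\]
By the choice of $\vec\pi$, one of $\pi'_j,\pi'_l$ is empty. By the choice of $\sigma$, it is not $\pi'_j$. So $\pi'_l=\emptyset$ and $\pi'_j=\pi_j$, as claimed.

Symmetric polynomials separate multisets. So there is a symmetric polynomial $f$ over $\mathbb F$ that equals $1$ at $x^0_{\vec\pi}$ and vanishes at $x^0_{\vec\pi'}$ for every other $\vec\pi'\in\mathcal P$. For large $m$, all terms of
\[
\sum_{\vec\pi'\in\mathcal P}\bar e_{\vec\pi'}\,f(x_{\vec\pi'})^m
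\]
with $\vec\pi'\ne\vec\pi$ are regular at $u_l=u_j+\sigma$. The term of $\vec\pi$ has a pole there by Lemma~\ref{lem:quot}(c), because $u_j+\sigma\in x_{\vec\pi}$. But the sum is a polynomial in $u_l$, by Lemma~\ref{lem:quot}(d) and linearity in $f^m$. This contradiction shows that $\hbar\nmid\hat D_n$.

The restriction of $\hat D_n$ to $\hbar=0$ is thus the leading term of the restriction of $\hat K_n$ to $q_1q_2q_3=1$. Its degree is the codimension $3n^2-\dim\hat\C_n$.

\subsubsection{Dimension count}
The right hand side of Conjecture~\ref{conj} vanishes to order $2n(n-1)$, twice the codimension of the commuting scheme. The conjecture for a given $n$ therefore implies $\dim\hat\C_n=n^2+2n$. The dimension is larger for $n\ge30$, by the construction of Guralnick \cite{Gu} and Holbrook--Omladi\v c \cite{HO}, which we recall.

Let $n=2a+b$ with $a\le b\le2a$, and fix a flag $\CC^n\supset F_1\supset F_2\supset0$ with successive quotients of dimensions $a,b,a$. The matrices that map each term into the next form a space of dimension $2ab+a^2$. Commutativity of three of them amounts to $3a^2$ equations, so every component of the solution set has dimension at least $6ab$.

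Let $\mathfrak m=(A,B,C)$. The conditions $\mathfrak m\,\CC^n=F_1$ and $\mathfrak m^2\,\CC^n=F_2$ are open on this set. They are realized by a direct sum of $2a-b$ copies of $\CC[A]/(A^3)$ and $b-a$ copies of $\CC[A,B]/(A^2,B^2)$. Under these conditions the triple determines the flag, so varying the flag adds $2ab+a^2$ dimensions. Adding scalars to $A,B,C$ gives three more. Hence
\[
\dim\hat\C_n\ge8ab+a^2+3=\tfrac{16}{15}n^2+3-15\big(a-\tfrac{4n}{15}\big)^2.
\]
For $n\ge30$, the integer $a$ nearest to $4n/15$ satisfies $3a\le n\le4a$, as required. At $n=30$ the bound is $n^2+2n+3$. For $n\ge31$ it is at least $\frac{16}{15}n^2-\frac34>n^2+2n$. This completes the proof of Theorem~\ref{thm:false}.\qed

\subsection{Proof of Theorem~\ref{thm:true}}
We return to multiplicative variables, and take $n\ge2$ (for $n=1$, $\mathcal H=\OO$ works). Let $F_\bullet$ be the minimal free resolution of $R$ over $S$. Then $F_\bullet[C]$ resolves $R[C]$, which is annihilated by $w=\tr([A,B]C)$.

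By \cite{Sh} and \cite[Theorem~7.1]{Ei}, there are operators $\sigma_k$ on $F_\bullet[C]$, of homological degree $2k-1$ and torus weight $\kappa^k$, such that $\sigma_0$ is the differential and $D=\sum_k\sigma_k$ satisfies $D^2=w$. This makes
\[
E=E^0\oplus E^1,\qquad E^\epsilon=\bigoplus_kF_{2k+\epsilon}[C]\otimes\kappa^{-k}
\]
a matrix factorization of $w$. Define
\[
\mathcal H=H\big(\End_P(E),[D,-]\big).
\]
After twisting $\Hom(E^1,E^0)$ by $\kappa$, the two differentials of this $2$-periodic complex are homogeneous, of weights $\kappa$ and $1$. So $\mathcal H$ is equivariant for the full torus.

Differentiating $D^2=w$ shows that each partial derivative of $w$ acts on $\End_P(E)$ by a null-homotopic map. These derivatives are the equations of $\hat\C_n$. Hence $\mathcal H$ is a coherent sheaf of algebras on $\hat\C_n$.

(a) Up to homotopy, $E$ depends only on the $\bar P$-module $R[C]$, compatibly with completion (see \cite{Ei} and \cite[\S2]{Dy}). Consider a point where $A$ has distinct eigenvalues $a_i$, and write $B$ and $C$ in a local eigenbasis of $A$. Then
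\[
w=\sum_{i\ne j}f_{ij}\,g_{ij},\qquad f_{ij}=(a_i-a_j)B_{ij},\qquad g_{ij}=C_{ji}.
\]
The $f_{ij},g_{ij}$ are part of a system of local coordinates. The $f_{ij}$ define $R[C]$, and the $f_{ij},g_{ij}$ together define $\hat\C_n$. Locally, $E$ is thus homotopy equivalent to the tensor product of the rank one factorizations $(f_{ij},g_{ij})$. For a single factor $(f,g)$, the endomorphism complex has cohomology $\OO/(f,g)$, in even degree and generated by the identity. The K\"unneth formula gives (a).

(b) At $\kappa=1$ the differentials preserve weights. The class of $\mathcal H^0-\mathcal H^1$ then equals that of the even part minus the odd part of $\End_P(E)$, namely
\[
([E^0]-[E^1])\,([E^0]-[E^1])^*=K_n(q_1,q_2;x)\,K_n(q_1^{-1},q_2^{-1};x^{-1}).
\]
Transposition of matrices shows that $K_n$ is invariant under $x\mapsto x^{-1}$, whence (b).

Finally, suppose that $\hat\C_n$ is irreducible. Its codimension is then $2n(n-1)$. By (a), $\mathcal H^0$ and $\OO_{\hat\C_n}$ have the same generic multiplicity, while $\mathcal H^1$ has smaller support. So the term of degree $2n(n-1)$ of $K(\mathcal H^0)-K(\mathcal H^1)$ is $\hat D_n$. By (b), its restriction to $q_1+q_2+q_3=0$ is $(-1)^{n(n-1)}D_n^2=D_n^2$.\qed

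\subsection{Concluding remarks}
Corollary~\ref{cor:betti}(a) has a relative in the work of Lachowska and Qi \cite{LQ}, where the symplectic form of the Springer resolution produces an $\mathfrak{sl}_2$-action on the cohomology of its polyvector fields.

The proof of Theorem~\ref{thm:false} uses only that $Z$ is a positive combination of components of the same dimension. It therefore applies equally to the reduced scheme of commuting triples, which does not satisfy Conjecture~\ref{conj} for $n\ge30$ either. We do not know the smallest $n$ for which the conjecture fails. Nor do we know whether the principal component alone has multidegree $D_n^2$ at $q_1+q_2+q_3=0$ for all $n$.

Theorem~\ref{thm:triality} holds in all types, whereas Proposition~\ref{prop:vanishing} relies on the fibration of the flag variety over projective space. It would be interesting to know whether the staircase bounds the Betti table for every reductive Lie algebra.

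\end{document}
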